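\documentclass[twoside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{geometry}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ione}{\mathfrak{i}_1}
\newcommand{\rarr}{\rightarrow}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Spec}{Spec}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Rk}[Def]{Remark}
\theoremstyle{plain}
\newtheorem{Th}[Def]{Theorem}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Cr}[Def]{Corollary}
\newtheorem{Lm}[Def]{Lemma}

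\begin{document}

\title{Chow groups of quadrics below the first Witt index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Chow groups of an arbitrary anisotropic quadric $Q$, over a field of
characteristic not 2, in dimensions less than its first Witt index.
For such $j$ below the middle dimension, $CH_j(Q)$ is the sum of $\ZZ$ and
$\lfloor\log_2(j+1)\rfloor$ copies of $\ZZ/2$, and cycles are classified by their
characteristic numbers. The main step holds for all quadrics: every cycle of positive dimension
is rationally equivalent to a multiple of a linear section plus a cycle swept out by lines.
\end{abstract}

\maketitle

\section*{Introduction}

Over an algebraically closed field a smooth projective quadric is cellular,
and its Chow groups are free, with a basis of linear sections and linear subspaces.
Over a general field the rational cycles on a quadric $Q$ carry much of what is known about
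the underlying quadratic form. The Chow groups themselves are far less understood, because they
contain torsion which no splitting field can see.
To determine this torsion is an old problem of the theory of quadratic forms.

The problem has mostly been studied in small codimension.
N.~Karpenko computed $CH^2(Q)$ and bounded the torsion in $CH^3(Q)$ by means of K-theory (\cite{Kar}),
and P.~Sechin and N.~Semenov used Morava K-theories to reach higher codimensions
for forms lying in a power of the fundamental ideal (\cite{SecSem}).
In small {\sl dimension} there is the theorem of R.~Swan and Karpenko that $CH_0(Q)$ has no torsion
(\cite{Swan, Kar}). The next group is already wild:
Karpenko and A.~Merkurjev found a quadric of dimension 5
for which the torsion of $CH_1(Q)$ is infinitely generated (\cite{KM1}).

There is one family for which everything is known.
M.~Rost computed the Chow groups of Pfister quadrics (\cite{Rost}), Karpenko and Merkurjev
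those of all excellent quadrics (\cite{KM2}),
and A.~Vishik and N.~Yagita did the same for algebraic cobordism (\cite{VY}).
These quadrics are built from Rost motives, which have a cyclic torsion group in some of the dimensions
$1,3,7,\ldots$ and no other torsion.
For other quadrics torsion elements were constructed by Vishik (\cite{VishTors}) and,
in $CH_1$, by O.~Haution (\cite[\S 8]{Hau}). These are lower bounds.
We know of no earlier general upper bound for $CH_j(Q)$ with $j>0$ fixed and $\dim Q$ large,
and the example above shows that such a bound needs a hypothesis.

We prove that a hypothesis on the first Witt index $\ione$ is enough.
Our main result is that for every anisotropic quadric, and every $j<\ione$ with $2j<\dim Q$,
$$ CH_j(Q)\cong \ZZ\oplus(\ZZ/2)^{\lfloor \log_2 (j+1)\rfloor}. $$
The isomorphism is given by the degree and by explicit characteristic numbers.
So in this range Rost's answer is valid for all quadrics, whatever their motives are.
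It applies, for example, to any anisotropic multiple $\pi\ot p$ of an $m$-fold Pfister form $\pi$
with $\dim p\ge 3$, and to all $j<2^m$.
In characteristic zero we also compute the algebraic cobordism groups $\Omega_j(Q)$ in the same range.
We do not compute $CH_j(Q)$ for $j\ge\ione$. The quadric of Karpenko and Merkurjev has $\ione=1$,
so even finite generation can fail for $j=\ione$.

A part of the argument needs no hypothesis. We show that for any smooth quadric and any $j\ge1$
the group $CH_j(Q)$ is generated by the linear section and by the cycles swept out by lines.
It follows that the motivic homology group $H_{2j,j}$ of the \v{C}ech simplicial scheme
of a quadric is always cyclic.

Let us comment on the method.
Given a subvariety $Y\subset Q$, we pass to the family of its secant lines.
This is a non-additive operation, with values in the Hilbert square of $Q$,
and $Y$ can be recovered from the result.
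The gain is that the Hilbert square of a quadric is a blow-up of a split Grassmannian,
even if the quadric is anisotropic. The ingredients have been used before for other purposes.
The blown-up square of a variety modulo the involution underlies Rost's degree formula
(cf. \cite{Mer}) and Vishik's symmetric operations (\cite{VishSym}).
D.~Krashen studied zero-cycles on homogeneous varieties through symmetric powers (\cite{Kra}).
For cubic hypersurfaces the Hilbert square was related to the variety of lines by
S.~Galkin and E.~Shinder (\cite{GS}), and applied to Chow groups by C.~Voisin (\cite{Voi})
and by M.~Shen (\cite{Shen}), whose theorem on the generation of 1-cycles by lines is the closest
analogue of ours that we know.

{\bf Outline.} Section \ref{prelim} collects the facts that we need on quadratic forms,
algebraic cobordism and Steenrod operations.
In Section \ref{sec_lines} we prove that linear sections and cycles swept out by lines generate
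the Chow groups (Theorem \ref{lines}).
In Section \ref{sec_cech} we introduce the \v{C}ech groups of a quadric and compute them
in dimensions less than $2\ione$.
The main result, Theorem \ref{main}, is stated in Section \ref{subsec_main},
and its corollaries are given in Section \ref{subsec_cor}.
Section \ref{subsec_proof} completes the proof by splitting $CH_j(Q)$ into a sum of \v{C}ech groups.

\section{Preliminaries}\label{prelim}

This section sets up the notation and lists the known results used below.
Throughout, $F$ is a field of characteristic different from 2.

\subsection{Quadrics and the first Witt index}

Let $q$ be a non-degenerate quadratic form on an $F$-vector space $V$ of dimension $d+2\ge 3$,
and let $Q\subset\PP(V)$ be the corresponding quadric, of dimension $d$.
Projective bundles parametrize lines.
We write $h$ for the hyperplane class, both on $\PP(V)$ and on $Q$.

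If $q$ is anisotropic, its {\bf first Witt index} $\ione=\ione(q)$ is the Witt index of $q$ over $F(Q)$.
The following facts about an anisotropic form $q$ are classical.
\begin{enumerate}[(Q1)]
\item It stays anisotropic over purely transcendental extensions and, by Springer's theorem,
over extensions of odd degree (\cite[IX.1.1, VII.2.7]{Lam}).
\item If it is isotropic over a field $E\supset F$, then its Witt index over $E$ is at least $\ione$
(\cite[\S 25]{EKM}).
\item If it has Witt index at least $r$ over $F(\sqrt b)$, then it has a subform
$\langle 1,-b\rangle\ot p$ with $\dim p=r$ (\cite[VII.3.1]{Lam}, applied $r$ times).
\end{enumerate}

\begin{Th}[Swan \cite{Swan}, Karpenko \cite{Kar}]\label{zero}
If $q$ is anisotropic, then $CH_0(Q)$ is the infinite cyclic group generated by the class $h^d$ of degree 2.
\end{Th}

\subsection{Chow groups and algebraic cobordism}

The letter $A$ stands either for the Chow groups $CH$ or, when $\mathrm{char}\,F=0$,
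for the algebraic cobordism $\Omega$ of Levine and Morel.
Lower indices denote dimension and upper indices codimension. Note that $A_j=0$ for $j<0$.

Both theories have projective push-forwards, a right exact localization sequence,
homotopy invariance for torsors under vector bundles, and the projective bundle theorem.
On smooth varieties they have products and pull-backs, satisfying the projection formula
and transversal base change (\cite{Ful, LM}).

\begin{Th}[Levine--Morel, \cite{LM}]\label{LMth}
The ring $\Omega_*(\Spec F)$ is the Lazard ring $\LL$, and $\Omega_*(X)\ot_\LL\ZZ=CH_*(X)$.
\end{Th}

Let $X$ be smooth and connected. The kernel of $\Omega^0(X)\rarr CH^0(X)=\ZZ$
lies in the ideal generated by classes of positive codimension, so it consists of nilpotents.
Hence an element of $A^0(X)$ is invertible if its image in $CH^0(X)$ is $\pm1$.
We need the projective bundle theorem in the following dual form.

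\begin{Lm}\label{pb}
Let $\cF$ be a vector bundle of rank $r>j$ on a smooth connected variety $X$,
let $f:\PP(\cF)\rarr X$ be the projection and let $\zeta=c_1(\cO(1))$. Then the map
$$ A_j(\PP(\cF))\rarr\bigoplus_{i=0}^{j}A_{j-i}(X),\qquad y\mapsto \bigl(f_*(\zeta^i y)\bigr)_i $$
is an isomorphism.
\end{Lm}
\begin{proof}
The classes $1,\zeta,\ldots,\zeta^{r-1}$ form a basis of $A^*(\PP(\cF))$ over $A^*(X)$.
The determinant of the matrix $\bigl(f_*(\zeta^{a+b})\bigr)_{0\le a,b<r}$ lies in $A^0(X)$
and maps to $\pm1$ in $CH^0(X)$, so the matrix is invertible.
This proves the claim with $i$ running from $0$ to $r-1$, and the summands with $i>j$ are zero.
\end{proof}

For $k\ge0$ let $u_k\in\LL$ be the class of a smooth quadric of dimension $2^k-1$; thus $u_0=2$.
We denote by $I=\bigoplus_i I_i$ the ideal of $\LL$ generated by all $u_k$.
The additive Chern number of a quadric of dimension $e\ge 1$ is $2(e+2-2^e)$,
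which is congruent to 2 modulo 4 for odd $e$.
By Milnor's criterion $u_1,u_2,\ldots$ are part of a system of polynomial generators of $\LL/2$.
In particular, $u_0,u_1,u_2,\ldots$ is a regular sequence in $\LL$.

\subsection{Characteristic numbers of cycles}

\begin{Th}[Brosnan \cite{Bro}, see also {\cite[\S\S 59--60]{EKM}}]\label{steenrod}
For projective $F$-varieties $X$ there are homomorphisms $\Sq_i:CH_j(X)/2\rarr CH_{j-i}(X)/2$
which commute with push-forwards and with field extensions,
and satisfy $\Sq_i[X]=c_i(-T_X)$ when $X$ is smooth.
\end{Th}

\begin{Def}\label{eta}
Let $X$ be a projective variety all of whose closed points have even degree. We define
$$\eta_j:CH_j(X)\rarr\ZZ/2,\qquad \eta_j(y)=\tfrac12\deg \Sq_j(y) \bmod 2.$$
\end{Def}

This makes sense because the degree of an element of $2CH_0(X)$ is divisible by 4.
The maps $\eta_j$ commute with push-forwards between such varieties.
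They are the numbers appearing in Rost's degree formula (\cite{Mer}), and the next computation is well known.

\begin{Lm}\label{eta_value}
If $q$ is anisotropic and $j=2^k-1\le d$, then $\eta_j(h^{d-j})=1$.
\end{Lm}
\begin{proof}
The class $h^{d-j}$ is represented by a smooth subquadric $Y$,
and $c(-T_Y)=(1+2h)(1+h)^{-j-2}$.
Modulo 2 the coefficient of $h^j$ is $\binom{2j+1}{j}=\binom{2^{k+1}-1}{j}$, which is odd.
Finally, $h^j$ has degree 2 on $Y$.
\end{proof}

\section{Cycles swept out by lines}\label{sec_lines}

In this section the form $q$ may be isotropic.
Let $G$ be the Grassmannian of planes in $V$, with tautological bundle $\cS$,
and let $L\subset G$ be the variety of totally isotropic planes, i.e. of lines on $Q$.
Pulling back to $\PP(\cS|_L)$ and pushing forward to $Q$, we get the {\bf cylinder map}
$$\Psi:CH_{j-1}(L)\rarr CH_j(Q).$$

\begin{Th}\label{lines}
For every smooth quadric $Q$ and every $1\le j\le d$ we have
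$$CH_j(Q)=\ZZ\cdot h^{d-j}+\Psi\bigl(CH_{j-1}(L)\bigr).$$
\end{Th}

\begin{Rk}
Vishik observed that the particular torsion 1-cycles constructed in \cite{KM1} lie in the image of $\Psi$,
so that $CH_0(L)$ can be infinitely generated (see the introduction of \cite{Kra}).
By Theorem \ref{lines} the group $CH_j(Q)$ is finitely generated whenever $CH_{j-1}(L)$ is.
\end{Rk}

There is nothing to prove for $d=1$, so we assume $d\ge2$.

\subsection{The Hilbert square of a quadric}

The form $q$ is a section of the rank 3 bundle $\Sym^2\cS^\vee$ on $G$, and its zero scheme is $L$.
As $q$ is non-degenerate, $L$ is smooth of codimension 3.

A subscheme of length 2 of $\PP(V)$ spans a unique line $\PP(\ell)$,
and it is cut out on this line by a non-zero binary form $\phi$.
It lies in $Q$ exactly when $q|_\ell$ is a multiple of $\phi$.
Hence the Hilbert scheme $H$ of subschemes of length 2 of $Q$ is the locus in $\PP(\Sym^2\cS^\vee)$
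where the section $q$ lies in the tautological line. This locus is the blow-up $\rho:H\rarr G$ along $L$.

As for any smooth variety, the universal subscheme over $H$ is the blow-up $Z$ of $Q\times Q$ along the diagonal.
The map $\pi:Z\rarr H$ is the quotient by the involution.
It is flat of degree 2, and it is \'etale outside the exceptional divisor $E\subset Z$.
Being the ramification divisor of a double cover, $E$ has class $\pi^*\delta$ for some $\delta\in CH^1(H)$.
Let $p:Z\rarr Q$ be the first projection, and put
$$\tau=p_*\pi^*:CH_j(H)\rarr CH_j(Q).$$

\begin{Lm}\label{image}
For $1\le j\le d$ the image of $\tau$ is contained in $\ZZ\cdot h^{d-j}+\Psi\bigl(CH_{j-1}(L)\bigr)$.
\end{Lm}
\begin{proof}
Let $g:D\rarr L$ be the exceptional divisor of $\rho$. It is a $\PP^2$-bundle; put $\zeta=c_1(\cO_D(1))$.
By the blow-up formula (\cite[Prop. 6.7]{Ful}) the group $CH_j(H)$ is generated by $\rho^*CH_j(G)$
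and by the images of $\zeta\cdot g^*CH_{j-1}(L)$ and $g^*CH_{j-2}(L)$.

Classes of the last two kinds are sums of classes supported on sets $g^{-1}(T)$,
where $T\subset L$ is an integral subvariety of dimension at most $j-1$.
The restriction of $p$ to $\pi^{-1}g^{-1}(T)$ factors through $\PP(\cS|_T)$,
which is integral of dimension $\dim T+1$.
So $\tau$ sends such a class to a multiple of $\Psi[T]$ if $\dim T=j-1$, and to zero otherwise.

Now let $a\in CH_j(G)$. Denote by $f:\PP(\cS)\rarr\PP(V)$ the projection from the flag variety,
and put $Z'=f^{-1}(Q)$. This is a projective bundle over $Q$.
The natural morphism $Z\rarr Z'$ is an isomorphism over $G\setminus L$, hence birational.
By the projection formula $\tau(\rho^*a)$ is the push-forward to $Q$ of the pull-back of $a$ to $Z'$.
By base change it is the restriction to $Q$ of a class on $\PP(V)$, and so a multiple of $h^{d-j}$.
\end{proof}

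\subsection{Recovering a cycle from its secants}

\begin{Lm}\label{secant}
Let $Y\subset Q$ be an integral closed subvariety of dimension $j\ge1$ which is generically smooth over $F$.
Then $[Y]$ lies in the image of $\tau$.
\end{Lm}
\begin{proof}
Let $Y_0\subset Y$ be the smooth locus, and let $\tilde Y\subset Z$ be the closure
of the complement of the diagonal in $Y_0\times Y_0$.
It is reduced, of pure dimension $2j$ and stable under the involution,
and $\pi$ is \'etale at its generic points.
Therefore $[\tilde Y]=\pi^*\Gamma$, where $\Gamma$ is the class of the reduced subscheme $\pi(\tilde Y)$. We get
$$\tau(\delta^j\cdot\Gamma)=p_*\bigl(E^j\cdot[\tilde Y]\bigr).$$

Since $p(\tilde Y)=Y$, the right-hand side comes from $CH_j(Y)=\ZZ\cdot[Y]$,
and the coefficient can be computed over $Y_0$.
There $\tilde Y$ coincides, in a neighbourhood of $E$, with the blow-up of $Y_0\times Y_0$ along the diagonal.
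So $E$ cuts out the $\PP^{j-1}$-bundle $\PP(T_{Y_0})$ on $\tilde Y$, and $\cO(E)$ restricts to $\cO(-1)$ on it.
Hence $\tau(\delta^j\cdot\Gamma)=(-1)^{j-1}[Y]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lines}]
If $F$ is perfect, every integral subvariety is generically smooth,
and the theorem follows from Lemmas \ref{image} and \ref{secant}.

In general, let $C$ be the quotient of $CH_j(Q)$ by $\ZZ\cdot h^{d-j}+\Psi(CH_{j-1}(L))$.
It has restriction and transfer maps for finite field extensions.
Every element of $C$ vanishes over a finite purely inseparable extension, so it has odd order.
It remains to show that $2C=0$.
The quadric has a point over an extension of degree at most 2,
so it suffices to check that $C=0$ when $Q$ has a rational point $x$.

In that case the tangent hyperplane at $x$ cuts out the cone swept out by the lines through $x$.
Its complement in $Q$ is $\mathbb{A}^d$,
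and the cone without its vertex is an $\mathbb{A}^1$-bundle over a closed subvariety of $L$.
By localization and homotopy invariance $\Psi$ is onto for $1\le j<d$. The case $j=d$ is trivial.
\end{proof}

\section{\v{C}ech groups of a quadric}\label{sec_cech}

\subsection{Definition and descent}

\begin{Def}
The {\bf \v{C}ech groups} of a smooth projective variety $X$ are
$$\cH_j^A(X)=\coker\bigl(p_{1*}-p_{2*}:A_j(X\times X)\rarr A_j(X)\bigr).$$
We write $\cH_j(X)$ for $\cH_j^{CH}(X)$.
\end{Def}

\begin{Rk}
The group $\cH_j(X)$ is the motivic homology group $H_{2j,j}$, with integral coefficients,
of the \v{C}ech simplicial scheme of $X$. We will not use this description.
\end{Rk}

\begin{Lm}\label{descent}
Let $X$ and $Y$ be smooth, projective and geometrically connected, with $Y(F(X))\neq\emptyset$.
\begin{enumerate}
\item The following sequence is exact:
$$A_j(Y\times Y\times X)\xrightarrow{p_{13*}-p_{23*}}A_j(Y\times X)\xrightarrow{p_{X*}} A_j(X)\rarr0.$$
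\item If also $X(F(Y))\ne\emptyset$, then there is an isomorphism $\cH^A_j(Y)\cong\cH^A_j(X)$
which takes the class of $p_{Y*}z$ to the class of $p_{X*}z$ for every $z\in A_j(Y\times X)$.
\end{enumerate}
\end{Lm}
\begin{proof}
1. Lift the closure of the graph of a rational map from $X$ to $Y$ to a class $e\in A_{\dim X}(Y\times X)$.
Then $p_{X*}e$ is invertible, and after dividing by it we may assume that $p_{X*}e=1$.
By the projection formula $p_{X*}$ is onto.
If $p_{X*}z=0$, put $u=p_{13}^*z\cdot p_{23}^*e$. Then
$$p_{13*}u=z\cdot p_X^*p_{X*}e=z,\qquad p_{23*}u=e\cdot p_X^*p_{X*}z=0.$$

2. Let $R_X$ and $R_Y$ be the kernels of $p_{X*}$ and $p_{Y*}$ on $A_j(Y\times X)$.
By part 1 the group $R_Y$ is the image of the difference of the two push-forwards from $Y\times X\times X$,
and $A_j(Y\times X\times X)\rarr A_j(X\times X)$ is onto.
Hence $p_{X*}$ identifies $A_j(Y\times X)/(R_X+R_Y)$ with $\cH^A_j(X)$.
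By symmetry $p_{Y*}$ identifies the same quotient with $\cH_j^A(Y)$.
\end{proof}

\subsection{The \v{C}ech groups are cyclic}

From now on $q$ is anisotropic.

Let $Y$ be an integral projective variety of dimension $j$ such that $q$ is isotropic over $F(Y)$.
A rational map $f$ from $Y$ to $Q$ gives a class $f_*[Y]\in CH_j(Q)$, the push-forward of the closure of its graph.
Its image in $\cH_j(Q)$ does not depend on $f$:
for a second map $g$, the class $(f,g)_*[Y]$ on $Q\times Q$ has the projections $f_*[Y]$ and $g_*[Y]$.
We denote this image by $\langle Y\rangle$.

\begin{Prop}\label{cyclic}
Half of the degree is an isomorphism $\cH_0(Q)\cong\ZZ$.
For $1\le j\le d$ the group $\cH_j(Q)$ is generated by $h^{d-j}$ and has order at most 2.
If moreover $j=2^k-1$, then $\eta_j$ induces an isomorphism $\cH_j(Q)\cong\ZZ/2$.
\end{Prop}
\begin{proof}
The first claim follows from Theorem \ref{zero}. Let $j\ge1$.
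If $T\subset L$ is integral of dimension $j-1$, the image of $\Psi[T]$ in $\cH_j(Q)$ is $\langle\PP(\cS|_T)\rangle$.
But $q$ is isotropic over $F(T)$, so there is a rational map from $\PP(\cS|_T)$ to $Q$ which factors through $T$.
Its image has dimension less than $j$, whence $\langle\PP(\cS|_T)\rangle=0$.
By Theorem \ref{lines} the class $h^{d-j}$ generates $\cH_j(Q)$.

Over a quadratic extension the quadric acquires a rational point. There we may use constant maps,
so the \v{C}ech group vanishes. By transfer $2\cH_j(Q)=0$.

Finally, $\eta_j\circ p_{1*}=\eta_j=\eta_j\circ p_{2*}$ on $CH_j(Q\times Q)$.
So $\eta_j$ factors through $\cH_j(Q)$, and Lemma \ref{eta_value} gives the last claim.
\end{proof}

\subsection{Vanishing in the other dimensions}

To kill the generator we need relations. They come from triples of values of $q$ whose product is a square.

\begin{Lm}\label{relation}
Let $T$ be an integral projective variety of dimension $j+1$, where $1\le j\le d$,
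and let $f_1,f_2,f_3:T\rarr\PP(V)$ be morphisms whose images are not contained in $Q$.
Put $D_i=f_i^*Q$ and $m_i=\deg (f_i^*h)^{j+1}$.
If the cycle $[D_1]+[D_2]+[D_3]$ is divisible by 2 and $m_1+m_2+m_3$ is odd, then $\cH_j(Q)=0$.
\end{Lm}
\begin{proof}
The class $f_{i*}[T]$ is $m_i$ times the class of a linear subspace of dimension $j+1$.
Intersecting with $Q$ we get $f_{i*}[D_i]=m_ih^{d-j}$ in $CH_j(Q)$ (\cite[Prop. 2.3]{Ful}).
Write $[D_i]=\sum_Y n_{i,Y}[Y]$, where $Y$ runs over the components of $D_1\cup D_2\cup D_3$.
Each $Y$ maps to $Q$, and $\langle Y\rangle$ does not depend on which map is used. So in $\cH_j(Q)$ we have
$$(m_1+m_2+m_3)\,h^{d-j}=\sum_Y(n_{1,Y}+n_{2,Y}+n_{3,Y})\langle Y\rangle.$$
The coefficients on the right are even, and the lemma follows from Proposition \ref{cyclic}.
\end{proof}

\begin{Prop}\label{vanish}
Let $1\le j\le d$ and $j<2\ione$. If $j+1$ is not a power of 2, then $\cH_j(Q)=0$.
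\end{Prop}
\begin{proof}
Let $a$ be the largest power of 2 dividing $j+1$, and put $r=j+2-a$.
Then $1\le a\le j$ and $r\le j+1\le2\ione$.
After scaling $q$ we may assume that $q(e)=1$ for some $e\in V$.
Choose a linear subspace $P\subset\PP(V)$ of dimension $a$, and put $K=F(P)$.
Let $x\in V_K$ represent the generic point of $P$, and let $c=q(x)$.

{\bf Step 1.} The form $q\perp -cq$ over $K$ has Witt index at least $2\ione$.

The form $q_K$ is anisotropic by (Q1). The vectors $e$ and $x$ are independent,
so they span a subform $\langle1,-b\rangle$ which represents $c$.
Thus $c$ is a norm from $K(\sqrt b)$, and $c\langle1,-b\rangle\cong\langle1,-b\rangle$.
By (Q2) and (Q3) the form $q_K$ has a subform $\psi=\langle1,-b\rangle\ot p$ of dimension $2\ione$.
Then $\psi\perp-c\psi$ is hyperbolic, which proves the claim.

{\bf Step 2.} Construction of three maps to $\PP(V)$.

View $x$ as the tautological section of $V\ot\cO(1)$ on $P$.
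The bundle $\cV=(V\ot\cO)\oplus(V\ot\cO(-1))$ on $P$ carries the quadratic form $(v,w)\mapsto q(v)-q(x)q(w)$.
By Step 1 its generic fibre has a totally isotropic subspace of dimension $r$.
Let $B$ be the closure of the corresponding point in the Grassmann bundle of $r$-dimensional subspaces of $\cV$.
Then $B\rarr P$ is birational, and the tautological subbundle $\cF\subset\cV_B$ is totally isotropic.

The variety $T_0=\PP(\cF)$ is integral and rational over $F$, of dimension $a+r-1=j+1$.
Put $\zeta=c_1(\cO_{T_0}(1))$, and let $\xi$ be the pull-back of the hyperplane class of $P$.
On $T_0$ we have sections
$$v\in\Gamma(V\ot\cO(\zeta)),\qquad w\in\Gamma(V\ot\cO(\zeta-\xi)),\qquad x\in\Gamma(V\ot\cO(\xi)),$$
the first two being the components of the inclusion of the tautological line into $\cV$. They satisfy
\begin{equation}\label{product}
q(v)=q(x)\,q(w).
\end{equation}
The section $x$ has no zeros, and $v$ and $w$ have no common zeros.
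So at a point where $v=0$ one of $x,w$ is a non-zero isotropic vector,
and at a point where $w=0$ the vector $v$ is non-zero and isotropic.
By (Q1), the zero schemes of $v$ and $w$ are proper closed subschemes of $T_0$ whose closed points have even degree.
For the same reason $q(v)$, $q(w)$ and $q(x)$ are non-zero at the generic point.

Let $T\rarr T_0$ be the blow-up of the product of the ideals of these two zero schemes.
On $T$ the zero schemes become Cartier divisors $E_1$ and $E_2$, whose closed points again have even degree.
The sections $v,w,x$ define morphisms $f_1,f_2,f_3:T\rarr\PP(V)$, with images not contained in $Q$, and
$$f_1^*h=\zeta-E_1,\qquad f_2^*h=\zeta-\xi-E_2,\qquad f_3^*h=\xi.$$

{\bf Step 3.} The hypotheses of Lemma \ref{relation} hold.

Taking divisors in (\ref{product}) we get $D_1+2E_1=D_3+D_2+2E_2$.
Hence $[D_1]+[D_2]+[D_3]$ is divisible by 2.

An intersection number involving $E_1$ or $E_2$ is the degree of a zero-cycle on that divisor, so it is even.
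Moreover $\xi^{a+1}=0$, and in particular $m_3=0$. Therefore, modulo 2,
$$m_1+m_2+m_3\equiv\deg\bigl(\zeta^{j+1}+(\zeta+\xi)^{j+1}\bigr)
\equiv\sum_{s=1}^{a}\binom{j+1}{s}\deg(\xi^s\zeta^{j+1-s}).$$
By the choice of $a$ the binomial coefficient is even for $0<s<a$ and odd for $s=a$.
What remains is $\deg(\xi^a\zeta^{r-1})=1$. Lemma \ref{relation} now gives $\cH_j(Q)=0$.
\end{proof}

\begin{Rk}
The classes which survive, one in each dimension $2^k-1$, correspond to the generators $r_k$
of the isotropic motivic cohomology of a point,
which Vishik computed over flexible fields (\cite{VishIso}).
In that computation all anisotropic varieties are used at once.
Here the field is arbitrary and the quadric is fixed.
\end{Rk}

\subsection{\v{C}ech groups in algebraic cobordism}

\begin{Prop}\label{cech_cob}
Let $\mathrm{char}\,F=0$, $0\le j\le d$ and $j<2\ione$.
Then the push-forward to the point is an isomorphism $\cH_j^\Omega(Q)\cong I_j$.
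\end{Prop}
\begin{proof}
Put $m=\lfloor\log_2(j+1)\rfloor$. For $0\le k\le m$ let $e_k\in\cH^\Omega_*(Q)$
be the class of a smooth subquadric $Y_k$ of dimension $2^k-1$.
By Theorem \ref{LMth} we have $\cH^\Omega_*(Q)\ot_\LL\ZZ=\cH_*(Q)$.
So Propositions \ref{cyclic} and \ref{vanish} and the graded Nakayama lemma show that
$e_0,\ldots,e_m$ generate the $\LL$-module $\cH^\Omega_*(Q)$ in dimensions at most $j$.
The two projections of $Y_k\times Y_l\subset Q\times Q$ give the relations $u_le_k=u_ke_l$.

Let $M$ be the $\LL$-module defined by these generators and relations.
We have maps $M\rarr\cH^\Omega_*(Q)\rarr\LL$, and the first is onto in dimension $j$.
As $u_0,\ldots,u_m$ is a regular sequence, the composition is an isomorphism of $M$
onto the ideal $(u_0,\ldots,u_m)$. In dimension $j$ this ideal coincides with $I$.
\end{proof}

\section{Cycles of dimension less than the first Witt index}\label{sec_main}

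\subsection{Statement of the main theorem}\label{subsec_main}

\begin{Th}\label{main}
Let $Q$ be an anisotropic quadric of dimension $d$ over a field $F$ of characteristic not 2,
with first Witt index $\ione$. Let $0\le j<\ione$ and $2j<d$, and put $m=\lfloor\log_2(j+1)\rfloor$.
\begin{enumerate}[i)]
\item The map
$$y\mapsto\Bigl(\tfrac12\deg(h^jy),\ \eta_1(h^{j-1}y),\ \eta_3(h^{j-3}y),\ \ldots,\ \eta_{2^m-1}(h^{j-2^m+1}y)\Bigr)$$
is an isomorphism $CH_j(Q)\cong\ZZ\oplus(\ZZ/2)^m$.
\item If $\mathrm{char}\,F=0$, then the push-forwards of $h^jy,\ h^{j-1}y,\ldots,\ y$ to the point define an isomorphism
$$\Omega_j(Q)\cong I_0\oplus I_1\oplus\cdots\oplus I_j.$$
\end{enumerate}
\end{Th}

\begin{Rk}
Since $2\ione\le d+2$, the condition $2j<d$ follows from $j<\ione$ with one exception:
$q$ is hyperbolic over $F(Q)$, hence similar to a Pfister form, and $j=d/2$.
The group $CH_{d/2}(Q)$ then has rank 2 and is known by \cite{Rost}.
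\end{Rk}

\begin{Rk}
The motive of the quadric of an anisotropic $n$-fold Pfister form is $\bigoplus_{0\le i<2^{n-1}}R(i)$,
where $R$ is the Rost motive, of dimension $2^{n-1}-1$.
In this case part i) is equivalent to Rost's computation of $CH_j(R)$ for $j<2^{n-1}-1$,
and part ii) is due to Vishik and Yagita (\cite{VY}). Our proof does not use these results.
\end{Rk}

\begin{Rk}
The condition $j<\ione$ cannot be replaced by $j\le\ione$.
Indeed, the 5-dimensional quadric of \cite{KM1} has infinitely generated $CH_1$, and so, by the theorem, it has $\ione=1$.
We do not know whether the range is optimal for each individual value $\ione>1$.
\end{Rk}

The theorem follows from Section \ref{sec_cech} once $A_j(Q)$ is split into \v{C}ech groups.
The idea of the splitting is this. Over a base which carries an isotropic subbundle of rank $j+1$,
the quadric and the ambient projective space have the same cycles of dimension $j$.
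If $j<\ione$, there is such a base with a point over $F(Q)$, and we can descend from it.
This is done in Section \ref{subsec_proof}.

\subsection{Corollaries}\label{subsec_cor}

\begin{Cr}
Let $Q$ and $j$ be as in Theorem \ref{main}, and let $E/F$ be a field extension.
\begin{enumerate}
\item If $Q_E$ is anisotropic, then $CH_j(Q)\rarr CH_j(Q_E)$ is an isomorphism.
\item If $\mathrm{char}\,F=0$, then $\Omega_j(Q)$ is a free abelian group of finite rank,
and $\Omega_j(Q)\rarr\Omega_j(Q_E)$ is injective for every $E$.
\end{enumerate}
\end{Cr}
\begin{proof}
The maps of Theorem \ref{main} commute with field extensions, and $\LL$ does not depend on the field.
In part 1 the theorem applies to $Q_E$, because $\ione(q_E)\ge\ione(q)$ by (Q2).
\end{proof}

\begin{Cr}
Let $q=\pi\ot p$ be anisotropic, where $\pi$ is an $n$-fold Pfister form and $p$ is any form of dimension at least 3.
Then $CH_j(Q)\cong\ZZ\oplus(\ZZ/2)^{\lfloor\log_2(j+1)\rfloor}$ for all $0\le j<2^n$.
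\end{Cr}
\begin{proof}
An isotropic form $\pi\ot p$ with $\dim p\ge2$ has Witt index at least $\dim\pi$ (\cite[\S 6]{EKM}).
Hence $\ione\ge2^n$. Also $2j\le2^{n+1}-2<d$.
\end{proof}

\subsection{Splitting into \v{C}ech groups}\label{subsec_proof}

Proposition \ref{split} below is the trace on cycles of Vishik's decomposition of the motive of a quadric
into motives of \v{C}ech simplicial schemes (\cite{VishMot}).
We give a direct proof, which works for both theories.

\begin{Lm}\label{ambient}
Let $2j<d$. Let $X$ be a smooth projective connected variety
with a totally isotropic subbundle $\cE\subset V\ot\cO_X$ of rank $j+1$.
Then the push-forward $A_j(X\times Q)\rarr A_j(X\times\PP(V))$ is an isomorphism.
\end{Lm}
\begin{proof}
Consider the closed subschemes $\PP(\cE)\subset C\subset X\times Q$, where $C=(X\times Q)\cap\PP(\cE^\perp)$.

The scheme $C\setminus\PP(\cE)$ projects to the quadric bundle of $\cE^\perp/\cE$,
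and is a torsor over it under a vector bundle of rank $j+1$.

The scheme $(X\times Q)\setminus C$ projects to $\PP(V/\cE)\setminus\PP(\cE^\perp/\cE)$.
For a vector $v\notin\cE^\perp$ the condition $q(v+e)=0$ is one non-constant affine-linear equation on $e\in\cE$.
So this projection is a torsor under a vector bundle of rank $j$.
Its target is in turn a torsor over $\PP(V/\cE^\perp)$ under a vector bundle of rank $d-2j$.
The sum of the two ranks is $d-j>j$.

By homotopy invariance $A_j$ vanishes on both of these locally closed pieces.
By localization the first of the two maps
$$A_j(\PP(\cE))\rarr A_j(X\times Q)\rarr A_j(X\times\PP(V))$$
is onto. The composition is bijective, because Lemma \ref{pb} identifies its source and its target,
compatibly, with $\bigoplus_{i=0}^jA_{j-i}(X)$. Hence both maps are bijective.
\end{proof}

\begin{Prop}\label{split}
If $0\le j<\ione$ and $2j<d$, then the map
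$$A_j(Q)\rarr\bigoplus_{i=0}^j\cH^A_i(Q),\qquad y\mapsto(h^{j-i}y)_i$$
is an isomorphism.
\end{Prop}
\begin{proof}
Let $W$ be the variety of totally isotropic subspaces of $V$ of dimension $j+1$.
It is smooth and projective, and it is geometrically connected since $2(j+1)<\dim V$.
The quadric has a point over $F(W)$, and $W$ has a point over $F(Q)$ because $j+1\le\ione$.
Consider the commutative square
$$\begin{array}{ccc}
A_j(W\times W\times Q)&\xrightarrow{\ p_{13*}-p_{23*}\ }&A_j(W\times Q)\\[2pt]
\downarrow&&\downarrow\\[2pt]
A_j(W\times W\times\PP(V))&\xrightarrow{\ p_{13*}-p_{23*}\ }&A_j(W\times\PP(V)).
\end{array}$$
The vertical maps are isomorphisms by Lemma \ref{ambient}.
The cokernel of the upper row is $A_j(Q)$ by part 1 of Lemma \ref{descent}.
The cokernel of the lower row is $\bigoplus_{i=0}^j\cH_i^A(W)$ by Lemma \ref{pb}.

The resulting isomorphism sends $y=p_{Q*}z$, where $z\in A_j(W\times Q)$, to the classes of $p_{W*}(h^{j-i}z)$.
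Part 2 of Lemma \ref{descent} identifies $\cH_i^A(W)$ with $\cH^A_i(Q)$,
and takes these classes to $p_{Q*}(h^{j-i}z)=h^{j-i}y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition \ref{split} with $A=CH$.
By Proposition \ref{cyclic} the summand $\cH_0(Q)$ is identified with $\ZZ$ by half of the degree,
and for $i=1,3,\ldots,2^m-1$ the summand $\cH_i(Q)$ is identified with $\ZZ/2$ by $\eta_i$.
The other summands vanish by Proposition \ref{vanish}, since $i\le j<\ione$. This proves i).
Part ii) follows from Proposition \ref{split} with $A=\Omega$ and Proposition \ref{cech_cob}.
\end{proof}

\end{document}
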